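# Localization at positive density in the Falicov–Kimball model, with and without disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two interacting species of fermions on $\mathbb Z^d$, $d\ge1$, one mobile and one static, both at positive density. At every positive temperature we prove spectral exponential and strong dynamical localization of the mobile particles near the bottom of their spectrum. No external disorder is needed: the Hamiltonian may be translation invariant. This follows from a localization theorem for Bernoulli potentials with arbitrary correlations, which assumes only that the single-site conditional probabilities are bounded below. At zero temperature, in a strong random potential, we prove localization at all energies in the interacting ground state.

## 1. Introduction

Multi-particle localization theory asks whether Anderson localization survives interaction. We study this question for the Falicov–Kimball Hamiltonian [FK, KL]

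$$\mathbf H_\Lambda=\sum_{x,y\in\Lambda}(-\Delta+V-\mu)(x,y)\,c_x^*c_y+U\sum_{x\in\Lambda}\eta_x\,c_x^*c_x+\sum_{x\in\Lambda}W_x\eta_x. \tag{1.1}$$

Here $c_x$ annihilates a mobile fermion and $\eta_x\in\{0,1\}$ is the occupation number of a static one. This is the Hubbard model with the hopping of one species switched off.

For a fixed number $N$ of interacting particles, localization was proved by Chulaevsky and Suhov [CS] and by Aizenman and Warzel [AW]; see also [KN]. Ekanga [E] treated low energies, for a log-Hölder continuous random potential. The estimates of these papers deteriorate as $N\to\infty$. Results at positive density concern one-dimensional systems, as in [Ma, SW], or the Hartree–Fock approximation, with a gap [Du] or at positive temperature [MS].

In the present paper the density is positive and the dimension is arbitrary. Theorem 2 shows that at every positive temperature the interaction alone localizes the low-energy states of the mobile particles. Such disorder-free localization was predicted in [AJRK]; see also [SKKM]. Theorem 3 proves complete localization in the ground state at strong disorder.

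The mobile particles see the potential $V+U\eta$, but the law of $\eta$ is determined by the mobile particles themselves. At positive temperature $\eta$ is a Bernoulli field whose correlations are unknown and may have long range. At zero temperature it is a discontinuous, nonlocal function of the disorder.

Localization for *independent* Bernoulli potentials was proved for $d=1$ in [CKM], and near the spectral edge in the continuum by Bourgain and Kenig [BK]. On the lattice, edge localization is due to Ding and Smart [DS] for $d=2$, to Li and Zhang [LZ] for $d=3$, and recently to Li, Liu and Zhang [LLZ] for all $d\ge2$. Hurtado [H] allows non-identical distributions. The theorem of von Dreifus and Klein [DK2] for correlated potentials requires continuous conditional distributions. Theorem 1 below removes independence from the lattice result in every dimension, with no mixing or stationarity assumption in its place.

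The main new ingredient is an eigenvalue concentration bound, Theorem 4. It uses neither Sperner's lemma nor a unique continuation theorem. We show that a resonant configuration can be modified in many ways, at one or two sites, so as to weaken the resonance slightly. A rank argument then shows that the modified configuration almost determines the sites that were changed.

Several ideas are borrowed. Moving eigenvalues by flipping sites comes from [BK]. The one-step propagation inequality (6.5) is a form of the cone property of [LZ], and the random tie-breaking follows the isolation lemma of [MVV]. The multi-scale analysis (MSA) follows [DK1, GK], and the passage from fixed to variable energy is a variant of [ETV].

We do not solve the positive-density problem for the Hubbard model itself. It is essential here that one species is static.

Section 2 states the results. Section 3 sets up the MSA, Section 4 carries out the induction, and Section 5 proves the main theorems. Two proofs are deferred to the Appendix.

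## 2. The model and the main results

### 2.1. Basic notations

We use the max-norm on $\mathbb Z^d$ and write $C_r(x)=\{y:|y-x|\le r\}$. A *rectangle* is a product of finite intervals, and its *sides* are their cardinalities. The operator $-\Delta$ has diagonal entries $2d$ and nearest-neighbor entries $-1$. For $B\subset\mathbb Z^d$, let

$$h_B(\eta)=(-\Delta+V+U\eta)\big|_B,\qquad G_B(z)=(h_B-z)^{-1},$$

with simple boundary conditions. The configuration obtained by flipping $\eta$ on a set $X$ is denoted $\eta^X$, and $\eta^y=\eta^{\{y\}}$. The eigenfunction correlator is

$$Q_\Lambda(x,y;I)=\sup_{\|f\|_\infty\le1}\big|\langle\delta_x,(f\mathbf 1_I)(h_\Lambda)\delta_y\rangle\big|.$$

The $\eta_x$ commute with $\mathbf H_\Lambda$. In the Gibbs state at inverse temperature $\beta$, the configuration $\eta$ has probability proportional to $e^{-\beta F_\beta(\eta)}$, where

$$F_\beta(\eta)=\sum_xW_x\eta_x+\operatorname{Tr}f_\beta(h_\Lambda(\eta)-\mu),\qquad f_\beta(s)=-\beta^{-1}\ln(1+e^{-\beta s}).$$

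In a ground state, $\eta$ minimizes $F_\infty$, where $f_\infty(s)=\min(s,0)$. Since $0\le f_\beta'\le1$, for every $\beta\le\infty$ we have

$$\big|\operatorname{Tr}f_\beta(h+\delta V)-\operatorname{Tr}f_\beta(h)\big|\le\sum_x|\delta V_x|. \tag{2.1}$$

### 2.2. Assumptions

We use two separate sets of assumptions.

**(P) Finite energy condition.** The potential $V$ is deterministic, $0\le V\le\bar V$, and $U>0$. The field $\eta$ is random, and for some $c>0$ and all $x$,

$$c\le\mathbb P\{\eta_x=1\mid\eta_y,\ y\ne x\}\le1-c.$$

This condition is preserved under conditioning on part of the field, under mixtures and under weak limits.

**(R) Random external potentials.** We have $U\neq0$, $V_x=\lambda v_x$ and $W_x=\lambda w_x-\nu$. The variables $v_x,w_x$ are independent and uniform on $[0,1]$. The field $\eta$ is the minimizer of $F_\infty$, which is almost surely unique.

### 2.3. Statement of the results

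**Theorem 1 (Correlated Bernoulli potentials).** *There exist $E^*,m_*,\zeta,C>0$, depending only on $d,U,c,\bar V$, with the following property. Let $\Lambda$ be a cube or $\mathbb Z^d$, assume* (P), *and put $I=[0,E^*]$.*

(i) *For all $x,y\in\Lambda$, $\ \mathbb E\,Q_\Lambda(x,y;I)\le Ce^{-|x-y|^\zeta}$.*

(ii) *If $\Lambda=\mathbb Z^d$, then almost surely the spectrum in $I$ is pure point, and each corresponding eigenfunction satisfies $|\psi(x)|\le C_\psi e^{-m_*|x|}$.*

Let $c_x^I=\sum_y\mathbf 1_I(h_\Lambda(\eta))(x,y)\,c_y$ be the part of $c_x$ with energy in $I$. Write $c_x^I(t)$ for its Heisenberg evolution under $\mathbf H_\Lambda$.

**Theorem 2 (Localization without disorder).** *Let $d\ge1$, $U>0$, $0<\beta<\infty$ and $\mu\in\mathbb R$. Let $V\ge0$ and $W$ be bounded, for instance $V\equiv0$ and $W$ constant. There exist $E^*,\zeta,C>0$ such that, in the Gibbs state of* (1.1) *on any cube $\Lambda$,*

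$$\Big\langle\sup_{t\in\mathbb R}\big|\{c_x^I(t),c_y^*\}\big|\Big\rangle_{\beta,\Lambda}\le Ce^{-|x-y|^\zeta},\qquad I=[0,E^*].$$

*Both conclusions of Theorem 1 hold for every infinite-volume limit of the law of $\eta$. If $V\equiv0$, the states in $I$ carry a positive density of mobile particles.*

The case $U<0$ reduces to this one by replacing $\eta$ with $1-\eta$ and shifting the energy.

**Theorem 3 (Complete localization in the ground state).** *There exist $\lambda_0,\zeta,C>0$, depending only on $d$ and $U$, with the following property. Assume* (R) *with $\lambda\ge\lambda_0$ and any $\mu,\nu\in\mathbb R$. Then, on any cube $\Lambda$,*

$$\mathbb E\,Q_\Lambda(x,y;\mathbb R)\le Ce^{-|x-y|^\zeta}.$$

*The same bound therefore holds for $\mathbb E|\langle c_x^*c_y\rangle|$ and $\mathbb E\sup_t|\langle\{c_x(t),c_y^*\}\rangle|$ in the ground state. Moreover, outside an event of probability $Ce^{-r^\zeta}$, the variable $\eta_x$ equals a function of the disorder in $C_r(x)$.*

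## 3. The MSA scheme

### 3.1. The general structure

Put

$$\alpha=16d+40,\qquad L_{k+1}=L_k^\alpha,\qquad m_0=L_0^{-1/4},\qquad m_{k+1}=m_k-2L_{k+1}^{-1/4}.$$

The integer $L_0$ is taken large enough, depending on $d,U,c,\bar V$ under (P), and only on $d,U$ under (R). Then $m_k\ge m_0/2$. When passing from scale $k$ to scale $k+1$, we write

$$\ell=L_k,\qquad L=L_{k+1},\qquad m=m_k,\qquad M=\ell^{d+2}.$$

Note that $m\ge\frac12\ell^{-1/4}$ and $\sqrt L=\ell^{8d+20}$.

**Definition 1.** An *$L_k$-box* is a pair $(B,x)$, where $B$ is a rectangle with sides at least $L_k+1$ and $x\in B\subset C_{L_k}(x)$. It is *$E$-good* if $\operatorname{dist}(E,\sigma(h_B))\ge e^{-\sqrt{L_k}}$ and

$$d\sum_{u\in B,\ |u-x|=L_k}|G_B(x,u;z)|\le e^{-m_k(L_k+1)}\qquad\text{for all }z\in E+i\mathbb R.$$

**Definition 2.** Let $B$ be a rectangle with sides at least $\ell+1$. A site $y\in B$ is *singular* if some $\ell$-box $(b,y)$ with $b\subset B$ is not $E$-good. A set is *sparse* if it is covered by fewer than $\ell$ cubes of radius $4\ell$.

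A sparse set has at most $M$ points. A set that is not sparse contains $\ell$ points at mutual distances greater than $4\ell$.

**Lemma 1.** *Let $z\in E+i\mathbb R$ and $(h_B-z)\psi=f$. If $y$ is not singular, then*

$$|\psi(y)|\le e^{\ell}\max_{C_\ell(y)}|f|+e^{-m(\ell+1)}\max_{C_{\ell+1}(y)}|\psi|. \tag{3.1}$$

*If no site within distance $r$ of $y$ is singular, then*

$$|\psi(y)|\le2e^{\ell}\max_{C_{r+\ell}(y)}|f|+e^{-mr}\|\psi\|_\infty. \tag{3.2}$$

*Proof.* For $b=B\cap C_\ell(y)$ we have

$$\psi(y)=\sum_{u\in b}G_b(y,u)f(u)+\sum_{u\in b,\ u'\in B\setminus b,\ u'\sim u}G_b(y,u)\psi(u').$$

This gives (3.1). Applying it $\lfloor r/(\ell+1)\rfloor+1$ times gives (3.2). ∎

**Lemma 2.** *Let $(B,x)$ be an $L$-box whose singular sites form a sparse set, and put $B_r=B\cap C_r(x)$. Suppose that $\operatorname{dist}(E,\sigma(h_{B_r}))\ge e^{-\sqrt L}$ for all $L^{3/4}\le r\le L$. Then $(B,x)$ is $E$-good.*

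*Proof.* Let $g(r)$ be the maximum of $|G_{B_r}(x,u;z)|$ over $u\in B$ with $|u-x|=r$. Then $g(L^{3/4})\le e^{\sqrt L}$. For $r<r'$ and $|u-x|=r'$,

$$G_{B_{r'}}(x,u)=\sum_{v,v'}G_{B_r}(x,v)\,G_{B_{r'}}(v',u),$$

where the sum runs over the bonds leaving $B_r$. Hence $g(r')\le e^{2\sqrt L}g(r)$.

Suppose that no singular site $y$ has $r<|y-x|\le r'$. Applying (3.2) to $G_{B_{r'}}(\cdot,v')$ at $u$ then gives an additional factor $e^{-m(r'-r-\ell-2)}$.

By sparseness, $(L^{3/4},L]$ splits into at most $2\ell$ intervals such that those free of singular radii have total length at least $L-L^{3/4}-9\ell^2$. Multiplying the bounds gives $d(3L)^dg(L)\le e^{-m(L+1)+2L^{3/4}}$, as required. ∎

### 3.2. Eigenvalue concentration bounds

Under (P), let $S(\eta)$ be the set of sites of $B$ that are singular for some $\eta^X$ with $|X|\le3$. Let $\mathcal G$ be the event that $S(\eta)$ is sparse.

**Theorem 4.** *Assume* (P). *Let $0\le E\le1$, and let $B$ be a rectangle with sides between $L^{3/4}$ and $2L+1$. Then*

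$$\mathbb P\{\operatorname{dist}(E,\sigma(h_B))<e^{-\sqrt L}\}\le2^{-\ell^2}+2\,\mathbb P(\mathcal G^c).$$

*Proof.* See the Appendix. ∎

Under (R) we use instead the classical Wegner estimate [W, K]. If the potential values in $B$ are independent with densities at most $\varrho$, then $\sigma(h_B)$ meets a given interval of length $\varepsilon$ with probability at most $C\varrho|B|\varepsilon$.

### 3.3. Initial scale estimates

We recall the Combes–Thomas estimate [K, Theorem 11.2]. If $\operatorname{dist}(z,\sigma(h_B))\ge\delta$ with $0<\delta\le1$, then

$$|G_B(x,y;z)|\le2\delta^{-1}e^{-\delta|x-y|/(12d)}.$$

**Lemma 3.** *Assume* (P). *For large $L_0$ there is $E^*\in(0,1]$ such that, for each $E\in[0,E^*]$, an $L_0$-box fails to be $E$-good with probability at most $\exp(-L_0^{1/\alpha})$.*

*Proof.* Partition the box $B$ into rectangles $b$ with sides between $s=\lfloor L_0^{1/10}\rfloor$ and $2s$. The field $\eta$ dominates independent Bernoulli variables of parameter $c$. So, outside an event of probability $|B|e^{-c^2s^d/2}$, each $b$ contains at least $c|b|/2$ occupied sites.

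Let $\phi$ be a real function on $b$ with mean $\bar\phi$. Then

$$\tfrac c2|b|\bar\phi^2\le2\sum_{x\in b}\eta_x\phi(x)^2+2\|\phi-\bar\phi\|^2,\qquad\|\phi-\bar\phi\|^2\le Cs^2\|\nabla\phi\|^2.$$

Summing over $b$ gives $h_B\ge c_1L_0^{-1/5}$, with $c_1>0$ independent of $L_0$. Take $E^*=\frac12c_1L_0^{-1/5}$. The Combes–Thomas estimate gives a decay rate of order $L_0^{-1/5}$, which is much larger than $m_0$. ∎

## 4. Multi-scale induction

### 4.1. Fields of finite energy

Let $q_k$ be the supremum of the probability that an $L_k$-box is not $E$-good. The supremum is over all boxes, all $E\in[0,E^*]$, and all $V$ and laws of $\eta$ satisfying (P). In particular, $q_k$ also bounds the conditional probability given $\eta$ outside the box.

**Theorem 5.** *For all $k\ge0$, $\ q_k\le\exp(-L_k^{1/\alpha})$.*

*Proof.* The case $k=0$ is Lemma 3. Assume the bound at scale $\ell$.

The event $\{y\in S(\eta)\}$ depends only on $\eta$ in $C_\ell(y)$. Flipping a given set of at most three sites changes probabilities by a factor at most $c^{-3}$. Counting boxes and flipped sets, we find that this event has probability at most $\ell^{6d}c^{-3}q_k$, conditionally on $\eta$ outside $C_\ell(y)$. For every rectangle in Theorem 4 we therefore have

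$$\mathbb P(\mathcal G^c)\le\big((3L)^d\ell^{6d}c^{-3}q_k\big)^\ell\le e^{-3\ell}.$$

Lemma 2, together with Theorem 4 applied to each $B_r$, now gives

$$q_{k+1}\le e^{-3\ell}+L\big(2^{-\ell^2}+2e^{-3\ell}\big)\le e^{-\ell}=\exp(-L^{1/\alpha}).\qquad∎$$

### 4.2. The ground state

Assume (R). Fix the cube $\Lambda$ and an energy $E\in\mathbb R$, and consider only scales $L_k$ smaller than the side of $\Lambda$. To recover independence, we allow an arbitrary environment outside each region.

Let $D\subset\Lambda$, $\sigma\in\{0,1\}^D$ and $\phi:\Lambda\setminus D\to\mathbb R$. Put

$$F_\phi(\sigma)=\sum_{x\in D}W_x\sigma_x+\operatorname{Tr}f_\infty(h-\mu),$$

where $h$ acts on $\Lambda$ and has potential $V+U\sigma$ on $D$ and $\phi$ elsewhere.

**Definition 3.** A configuration $\sigma$ is *$\delta$-stable in $D$* if there is a $\phi$ such that $F_\phi(\sigma)\le F_\phi(\sigma')+\delta$ for all $\sigma'\in\{0,1\}^D$.

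Stability depends only on the disorder in $D$, and it passes to subsets of $D$. The restriction of the ground state to any $D$ is $0$-stable. Put $\delta_k=e^{-\sqrt{L_k}}$ and $D_k(x)=\Lambda\cap C_{2L_k}(x)$.

**Definition 4.** A site $x$ is *$k$-regular* if both of the following hold.

(a) All $\delta_k$-stable configurations in $D_k(x)$ have the same value at $x$.

(b) For each of them, every $L_k$-box in $\Lambda$ centered at $x$ is both $E$-good and $\mu$-good.

**Lemma 4.** *Let $X\subset B\subset\Lambda$ and $0<\theta\le1$. Let $h'$ be obtained from $h$ by changing the potential by $\pm U$ at each site of $X$. Suppose that*

$$\big\|\mathbf 1_X\big(G_\Lambda(\mu+is)-G_B(\mu+is)\big)\mathbf 1_X\big\|\le\theta s^{-2}\qquad\text{for all }s>0.$$

*Then the values of $\operatorname{Tr}f_\infty(h'-\mu)-\operatorname{Tr}f_\infty(h-\mu)$ computed in $\Lambda$ and in $B$ differ by at most $C_U|X|\theta^{1/4}$.*

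*Proof.* See the Appendix. ∎

**Theorem 6.** *For $\lambda\ge\lambda_0(d,U)$ and all $k$, a site fails to be $k$-regular with probability at most $p_k=\exp(-L_k^{1/\alpha})$.*

*Proof.* Let $k=0$. By (2.1), condition (a) holds if $|W_x|>|U|+1$. By the Combes–Thomas estimate, (b) holds if

$$|V_y+2d-E'|\ge2d+|U|+1\qquad\text{for all }y\in\Lambda\cap C_{L_0}(x),\ E'\in\{E,\mu\}.$$

These conditions fail with probability at most $CL_0^d/\lambda$. This determines $\lambda_0\ge1$.

For the induction step, write $D=D_{k+1}(x)$ and $B_r=\Lambda\cap C_r(x)$. Let $S$ be the set of sites of $B_L$ that are not $k$-regular, and let $\mathcal G'$ be the event that $S$ is sparse. By independence,

$$\mathbb P(\mathcal G'^c)\le((3L)^dp_k)^\ell\le e^{-2\ell}.$$

*Few candidates.* Partition the range of $(V_y,W_y)_{y\in D}$ into cells with edges between $\tau/2$ and $\tau$, where $\tau=\delta_k/(8|D|)$. In each cell that meets $\mathcal G'$, fix a point $\omega_0\in\mathcal G'$.

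By (2.1), a configuration that is $\delta_{k+1}$-stable in $D$ at some point of the cell is $\delta_k$-stable at $\omega_0$. Its values on $B_L\setminus S(\omega_0)$ are therefore fixed. So its restriction to $B_L$ belongs to a family $\mathcal C$ of at most $2^M$ configurations, which depends only on the cell.

Let $F_r$ denote the energy $F_\infty$ of the isolated system in $B_r$. We exclude two events:

1. For some $\sigma\in\mathcal C$ and some rectangle $b\subset B_L$, the spectrum of $h_b(\sigma)$ comes within $e^{-\sqrt L}$ of $E$ or $\mu$.
2. For some $r\le L$ and some $\sigma,\sigma'\in\mathcal C$ with $\sigma_x\ne\sigma'_x$, we have $|F_r(\sigma)-F_r(\sigma')|\le2\delta_{k+1}$.

Given the cell, the variables are independent with densities at most $2/\tau$. We use the Wegner estimate for the first event and integrate over $W_x$ for the second. Their total conditional probability is at most

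$$C\,4^ML^{3d}\tau^{-1}e^{-\sqrt L}\le e^{-2\ell}.$$

*Regularity.* Suppose that $\mathcal G'$ occurs and that neither excluded event does. Then (b) follows from Lemma 2.

To prove (a), suppose that $\sigma,\sigma'$ are $\delta_{k+1}$-stable in $D$ and that $\sigma_x\ne\sigma_x'$. Put $\rho=L/(10\ell)$. Since $S$ is sparse, there is an integer $r\in[L/4,3L/4]$ such that no $y\in S$ has $\big||y-x|-r\big|\le\rho$. The set $X$ of sites in $B_r$ where $\sigma$ and $\sigma'$ differ is contained in $S$.

Take an environment in which $\sigma$ is stable, and let $z=\mu+is$. For $a,b\in X$,

$$G_\Lambda(a,b)-G_{B_r}(a,b)=\sum_{v,v'}G_{B_r}(a,v)\,G_\Lambda(v',b),$$

where the sum runs over the bonds leaving $B_r$. The first factor is at most $1/s$ in modulus. By (3.2), the second is at most $e^{-m\rho/2}/s$.

Since $m\rho\ge L\ell^{-5/4}/20$, Lemma 4 applies with an error less than $\delta_{k+1}$. The stability of $\sigma$ under flipping $X$ then gives $F_r(\sigma)\le F_r(\sigma')+2\delta_{k+1}$. Exchanging $\sigma$ and $\sigma'$ produces the second excluded event, a contradiction.

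Thus $x$ is $(k+1)$-regular outside an event of probability $2e^{-2\ell}\le p_{k+1}$. ∎

## 5. Proof of the results

### 5.1. Proof of Theorem 1

Let $|x-y|>2L_k$ and put $B_x=\Lambda\cap C_{L_k}(x)$. Let $\mathcal E_x$ be the set of $E\in I$ such that either $E\in\sigma(h_{B_x})$, or

$$|G_{B_x}(x,u;E)|\ge e^{-m_0L_k/2}\quad\text{for some $u$ with }|u-x|=L_k.$$

If $E\in\mathcal E_x$, then $(B_x,x)$ is not $E$-good. The Green functions are rational in $E$, of degree at most $|B_x|$. Hence $\mathcal E_x$ is a union of at most $CL_k^{2d}$ closed intervals, some of which may be points.

If $\mathcal E_x$ and $\mathcal E_y$ meet, then an endpoint of an interval of one set lies in the other set. Condition on the potential in the box that supplies the endpoint, and apply Theorem 5 to the other box. This gives

$$\mathbb P\{\mathcal E_x\cap\mathcal E_y\ne\emptyset\}\le CL_k^{2d}\exp(-L_k^{1/\alpha}). \tag{5.1}$$

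If $h_\Lambda\psi=E\psi$ with $E\in I\setminus\mathcal E_x$, then

$$|\psi(x)|\le e^{-m_0L_k/2}\sum_{|u-x|=L_k+1}|\psi(u)|. \tag{5.2}$$

*Proof of* (ii). We follow [DK1]. By (5.1) and the Borel–Cantelli lemma, the following holds almost surely. For every $x$ and all large $k$, the set $\mathcal E_x$ is disjoint from every $\mathcal E_y$ with $2L_k<|y-x|\le6L_{k+1}$.

Let $\psi$ be a polynomially bounded solution at an energy $E\in I$, with $\psi(x)\ne0$. By (5.2), $E\in\mathcal E_x$ for all large $k$. So (5.2) holds at every site of the annulus above.

If $4L_k<|y-x|\le4L_{k+1}$, we can iterate (5.2) from $y$ over the distance $|y-x|/2$. This gives $|\psi(y)|\le e^{-m_0|y-x|/7}$ for large $k$. Since spectrally almost every energy admits a nonzero polynomially bounded solution [K, Section 7], (ii) follows.

*Proof of* (i). The spectrum in $I$ is pure point, by (ii) if $\Lambda=\mathbb Z^d$. Hence $Q_\Lambda(x,y;I)\le\sum_i|\psi_i(x)\psi_i(y)|$, where the $\psi_i$ are orthonormal eigenfunctions with energies in $I$.

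If $\mathcal E_x\cap\mathcal E_y=\emptyset$, each $\psi_i$ satisfies (5.2) at $x$ or at $y$. The Cauchy–Schwarz inequality then gives

$$Q_\Lambda(x,y;I)\le2(2L_k+3)^de^{-m_0L_k/2}.$$

In all cases $Q_\Lambda\le1$. Take the largest $k$ with $2L_k<|x-y|$ and use (5.1). This proves (i) for any $\zeta<\alpha^{-2}$. ∎

### 5.2. Proof of Theorem 2

By (2.1), flipping one site changes $F_\beta$ by at most $U+\|W\|_\infty$. So the law of $\eta$ satisfies (P) with

$$c=\big(1+e^{\beta(U+\|W\|_\infty)}\big)^{-1},$$

uniformly in $\Lambda$, and so do its limits. Since $\eta$ is conserved,

$$\{c_x^I(t),c_y^*\}=\big(e^{-it(h_\Lambda(\eta)-\mu)}\mathbf 1_I(h_\Lambda(\eta))\big)(x,y).$$

The localization statements now follow from Theorem 1.

Let $V\equiv0$. Choose $s$ so large that $-\Delta$ on a cube of side $s$ has an eigenvalue below $E^*$. Such a cube is free of static particles with probability at least $c^{s^d}$. Using trial functions on non-adjacent cubes, we see that the expected number of eigenvalues in $I$ is at least a positive multiple of $|\Lambda|$ for large $\Lambda$. Each of these levels is occupied with probability at least $(1+e^{\beta(E^*-\mu)})^{-1}$. ∎

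### 5.3. Proof of Theorem 3

Let $\hat\eta_y$ be the common value at $y$ of the $\delta_k$-stable configurations in $D_k(y)$ if they all agree, and $0$ otherwise. It depends only on the disorder in $C_{2L_k}(y)$. By Theorem 6, $\mathbb P\{\eta_y\ne\hat\eta_y\}\le p_k$. This proves the last assertion.

Let $I$ be a compact interval containing all possible spectra. Define $\hat{\mathcal E}_x$ as in Section 5.1, with $\hat\eta$ in place of $\eta$. By Theorem 6, each fixed $E$ belongs to $\hat{\mathcal E}_x$ with probability at most $CL_k^dp_k$.

For $|x-y|>6L_k$, the sets $\hat{\mathcal E}_x$ and $\hat{\mathcal E}_y$ are independent. The endpoint argument shows that they meet with probability at most $CL_k^{3d}p_k$. They coincide with $\mathcal E_x$ and $\mathcal E_y$ outside an event of probability $CL_k^dp_k$. We conclude as in the proof of Theorem 1(i). ∎

## 6. Appendix

### 6.1. Proof of Theorem 4

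**Step 1. Determinants.** Put $z=E+ie^{-\sqrt L}$ and $G=G_B(z)$, and let $E_i$ be the eigenvalues of $h_B(\eta)$. Define

$$Z(\eta)=|\det(h_B(\eta)-z)|,\qquad\Psi(\eta)=\sum_i\ln^+\frac{e^{-2\ell}}{|E_i-z|}.$$

The event in the theorem implies $\Psi\ge\sqrt L/2$.

Flipping $y$ changes the potential there by $U_y=U(1-2\eta_y)$. Define the symmetric matrix

$$A(y,y')=G(y,y')+\delta_{yy'}/U_y.$$

For every $X\subset B$,

$$Z(\eta^X)=U^{|X|}\,\big|\det A|_{X\times X}\big|\;Z(\eta). \tag{6.1}$$

We also have $\ln Z+\Psi=\sum_i\ln\max(|E_i-z|,e^{-2\ell})$. The function being summed has total variation at most $5\ell$ on $[0,4d+\bar V+U]$. By interlacing, one flip changes the sum by at most $5\ell$. Hence

$$\Psi(\eta^X)\ge\Psi(\eta)-\ln\frac{Z(\eta^X)}{Z(\eta)}-5\ell|X|. \tag{6.2}$$

**Step 2. The resonant part has low rank.** Suppose that a sparse set $S$ contains every site that is singular for $\eta$ or for some $\eta^y$. Let $P$ be the spectral projection of $h_B(\eta)$ onto $[E-e^{-2\ell},E+e^{-2\ell}]$. Put $\tilde G=G(1-P)$, so that $\|\tilde G\|\le e^{2\ell}$.

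We claim that $\operatorname{rank}P\le M$. Otherwise some nonzero $\psi\in\operatorname{Ran}P$ vanishes on $S$. At a maximum point of $|\psi|$, (3.1) gives

$$1\le e^{-\ell}|B|^{1/2}+e^{-m(\ell+1)},$$

which is false.

For a normalized eigenfunction $\psi_i\in\operatorname{Ran}P$, inequality (3.1) gives a factor $e^{-\ell}+e^{-m(\ell+1)}\le e^{-m(\ell+1)/2}$ at every step taken outside $S$. Therefore

$$|\psi_i(y)|\le e^{-m\operatorname{dist}(y,S)/2}. \tag{6.3}$$

Now let $y,y'$ be at distance at least $\ell^2$ from $S$. We claim that

$$|\tilde G(y,y')|\le e^{-\ell^{3/2}}\ \text{ if }|y-y'|\ge\ell^2,\qquad|\tilde G(y,y)+1/U_y|\ge e^{-2\ell}. \tag{6.4}$$

Indeed, $\psi=\tilde G\delta_{y'}$ solves $(h_B-z)\psi=\delta_{y'}-P\delta_{y'}$, and $\|P\delta_{y'}\|_\infty\le Me^{-m\ell^2/2}$ by (6.3). The first bound follows from (3.2) with $r=\ell^2/2$.

For the second bound, take $\psi=\tilde G\delta_y$ and $t=|\psi(y)+1/U_y|$. Then

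$$(h_B(\eta^y)-z)\psi=(1+U_y\psi(y))\delta_y-P\delta_y.$$

Applying (3.2) to the configuration $\eta^y$ gives $|\psi(y)|\le2e^\ell Ut+e^{-\ell^{3/2}}$. Since $1/U\le t+|\psi(y)|$, we obtain $t\ge e^{-2\ell}$.

**Step 3. A configuration has few records.** Write $y^{(1)}$ for the first coordinate of $y$. Fix a set $\mathcal A$ of $\ell$ values taken by $y^{(1)}$ on $B$, with spacing $\lfloor L^{3/4}/(2\ell)\rfloor$. A *slab* is a set

$$\Sigma(a,\rho)=\{y\in B:|y^{(1)}-a|\le\rho\},\qquad a\in\mathcal A,\quad\rho\in\mathbb N.$$

Fix numbers $\xi_y\in[0,\ell^3]$, $y\in B$. We call $y$ a *record* of $\eta$ if there is a slab $\Sigma\ni y$ such that

$$Z(\eta^y)\le e^{-\ell^2}Z(\eta),\qquad Z(\eta^{\{y,v\}})\le e^{-\ell^2+2\xi_y-2\xi_v}Z(\eta)\quad\text{for all }v\in\Sigma\setminus\{y\}.$$

*Claim. Under the hypothesis of Step 2, $\eta$ has at most $K=\ell^{3d+5}$ records.*

Divide $[0,\ell^3]$ into $4\ell$ intervals of length $\ell^2/4$. Classify the records by the value $a$ of their slab and by the interval containing $\xi_y$. There are at most $4\ell^2$ classes.

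Suppose that one class contains a set $Y$ of $M+1$ records, at distance at least $\ell^2$ from each other and from $S$. Slabs with the same $a$ are nested. So, of any two sites $y,v\in Y$, one belongs to the slab of the other. By (6.1),

$$U|A(y,y)|\le e^{-\ell^2},\qquad U^2\,|A(y,y)A(v,v)-A(y,v)^2|\le e^{-\ell^2/2}.$$

Thus every entry of $A|_{Y\times Y}$ has modulus at most $e^{-\ell^{3/2}}$.

Now $GP=A-\tilde G-\operatorname{diag}(1/U_y)$. By (6.4), the restriction of $GP$ to $Y\times Y$ is strictly diagonally dominant. It therefore has rank $M+1$, which contradicts $\operatorname{rank}P\le M$.

Including the sites near $S$, there are at most $(4\ell^2+1)M(2\ell^2+1)^d\le K$ records. This proves the claim.

**Step 4. A resonant configuration admits many moves.** Let $\eta\in\mathcal G$ with $\Psi(\eta)\ge\sqrt L/4$. Step 2 applies with $S=S(\eta)$. Since $S$ is sparse, we can choose $a\in\mathcal A$ whose hyperplane is at distance at least $L^{3/4}/(5\ell)$ from $S$. Put

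$$g(\rho)=\max\{|A(y,y')|:y,y'\in\Sigma(a,\rho)\},\qquad J=\ell^{6d+11}.$$

The function $g$ has three properties.

First, $g(1)\le e^{3\ell}$. This follows from $\|\tilde G\|\le e^{2\ell}$, (6.3) and $\operatorname{Im}z=e^{-\sqrt L}$.

Second, $g(\rho)\ge e^{10J\ell^3}$ when the slab is all of $B$. Indeed, at most $M$ terms of $\Psi$ are nonzero, so $\|G\|\ge e^{\sqrt L/(4M)}$. Some entry of $G$ has modulus at least $\|G\|/|B|$.

Third, for $\rho\ge2$,

$$g(\rho)\le C\,(g(\rho-1)+1),\qquad C=C(d,U,\bar V). \tag{6.5}$$

To see this, let $|y^{(1)}-a|=\rho$, and let $p$ be the neighbor of $y$ closer to the hyperplane. The equation $(h_B-z)G(\cdot,y')=\delta_{y'}$ at $p$ expresses $G(y,y')$ through $\delta_{py'}$ and values $G(v,y')$ with $v\in\Sigma(a,\rho-1)$. Doing the same in the second variable gives (6.5).

Consequently, for each $j=1,\dots,J$ there is a slab $\Sigma_j=\Sigma(a,\rho_j)$ with

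$$10j\ell^3\le\ln g(\rho_j)\le(10j+1)\ell^3.$$

Now take the $\xi_y$ to be independent exponential variables of mean $20\ell^2$, independent of $\eta$. Maximize

$$\Phi(y,y')=\ln|A(y,y')|+\xi_y+\xi_{y'}$$

over $y,y'\in\Sigma_j$, allowing $y=y'$. The maximizing set $X_j=\{y,y'\}$ is almost surely unique. We call $j$ *successful* if both of the following hold:

- $\max_v\xi_v\le\ell^3$;
- for each $u\in X_j$, every pair in $\Sigma_j$ not containing $u$ has $\Phi\le\max\Phi-\ell^2$.

The first condition fails with probability at most $|B|e^{-\ell/20}\le1/10$.

For the second, fix $u$ and condition on all the other variables. Then $u\in X_j$ exactly when $\xi_u$ exceeds a threshold $t_u\ge0$. The required margin holds if $\xi_u\ge t_u+\ell^2$. By the memoryless property,

$$\mathbb P\{u\in X_j\text{ and the margin fails for }u\}\le\tfrac1{20}\,\mathbb P\{u\in X_j\}.$$

The sum over $u$ is at most $1/10$, since $|X_j|\le2$. So each $j$ is successful with probability at least $1/2$.

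Let $j$ be successful. Put $\gamma=|A(y,y')|$ and $\eta'=\eta^{X_j}$. Then

$$(10j-2)\ell^3\le\ln\gamma\le(10j+1)\ell^3. \tag{6.6}$$

In particular, different successful indices give different sets $X_j$. We check that *each site of $X_j$ is a record of $\eta'$*, with the slab $\Sigma_j$.

*Case $y=y'$.* Here $Z(\eta')=U\gamma Z(\eta)$, so the first record inequality follows from (6.6). For $v\ne y$ we have $(\eta')^{\{y,v\}}=\eta^v$. The margin gives $|A(v,v)|\le\gamma e^{-\ell^2+2\xi_y-2\xi_v}$, and the second inequality follows from (6.1).

*Case $y\ne y'$.* The margin gives

$$|A(y,y)|\le\gamma e^{-\ell^2+\xi_{y'}-\xi_y},\qquad|A(y',y')|\le\gamma e^{-\ell^2+\xi_y-\xi_{y'}}.$$

Hence

$$\tfrac12U^2\gamma^2\le Z(\eta')/Z(\eta)\le2U^2\gamma^2.$$

By symmetry it suffices to treat $y$. We have $(\eta')^y=\eta^{y'}$ and $Z(\eta^{y'})\le U\gamma e^{\ell^3}Z(\eta)$. With (6.6), this gives the first record inequality.

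For $v=y'$ we have $(\eta')^{\{y,v\}}=\eta$, and the second inequality again follows from (6.6). For $v\in\Sigma_j\setminus X_j$ we have $(\eta')^{\{y,v\}}=\eta^{\{y',v\}}$. The margin gives

$$|A(y',y')A(v,v)|+|A(y',v)|^2\le2\gamma^2e^{-2\ell^2+2\xi_y-2\xi_v},$$

and the second inequality follows from (6.1).

In both cases, (6.2) and (6.6) also give

$$\Psi(\eta')\ge\Psi(\eta)-R,\qquad R=22J\ell^3. \tag{6.7}$$

**Step 5. Counting.** Let $t\ge\sqrt L/4$. For fixed $\xi$, consider the pairs $(\eta,j)$ with $\eta\in\mathcal G$, $\Psi(\eta)\ge t$ and $j$ successful. Map each such pair to $\eta'=\eta^{X_j}$.

An image $\eta'$ satisfies the hypothesis of Step 2, because $\eta'$ and its single flips differ from $\eta\in\mathcal G$ in at most three sites. So $\eta'$ has at most $K$ records. The set $X_j$ consists of one or two of them, and together with $\eta'$ it determines $\eta$ and $j$. Hence $\eta'$ has at most $K^2$ preimages.

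By (P), $\mathbb P(\eta)\le c^{-2}\mathbb P(\eta')$. We sum over the pairs, average over $\xi$, and use (6.7):

$$\frac J2\,\mathbb P\big(\mathcal G\cap\{\Psi\ge t\}\big)\le K^2c^{-2}\,\mathbb P\{\Psi\ge t-R\}.$$

Since $J=\ell K^2$, this gives

$$\mathbb P\{\Psi\ge t\}\le\tfrac12\,\mathbb P\{\Psi\ge t-R\}+\mathbb P(\mathcal G^c).$$

Finally, $\ell^2R\le\sqrt L/4$. We may therefore start at $t=\sqrt L/2$ and apply the last inequality $\ell^2$ times. This proves Theorem 4. ∎

### 6.2. Proof of Lemma 4

Let $D=h'-h$. From $|x|=\pi^{-1}\int_0^\infty\ln(1+x^2/s^2)\,ds$ we obtain

$$\operatorname{Tr}f_\infty(h'-\mu)-\operatorname{Tr}f_\infty(h-\mu)=\tfrac12\operatorname{Tr}D-\frac1\pi\int_0^\infty\varphi(s)\,ds,$$

where

$$\varphi(s)=\ln\big|\det\big(1+DG(\mu+is)\big)|_{X\times X}\big|.$$

The inverse of this matrix is $(1-DG'(\mu+is))|_{X\times X}$, where $G'$ is the resolvent of $h'$. Both matrices have norm at most $1+|U|/s$. Hence, for the two versions of $\varphi$,

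$$|\varphi_\Lambda|,\ |\varphi_B|\le|X|\ln\Big(1+\frac{|U|}s\Big),\qquad|\varphi_\Lambda-\varphi_B|\le|X|\,|U|\Big(1+\frac{|U|}s\Big)\frac\theta{s^2}.$$

Integrating the first bound over $s\le\theta^{1/3}$ and the second over $s\ge\theta^{1/3}$ proves the lemma. ∎
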